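\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Assumption}{Assumption}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Rad}{\mathfrak R_N}
\newcommand{\eps}{\epsilon}

\title{The computational cost of subgaussian mean estimation\\ with respect to general norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when the mean of a heavy-tailed random vector with unknown covariance can be estimated in a given norm both at the subgaussian rate and in polynomial time. The answer is governed by the smallest number $\kappa(K)$ such that, for all $x$ and $y$,
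\[
\norm{y}^2\le \kappa(K)^2\left(\frac{\norm{x+y}^2+\norm{x-y}^2}{2}-\norm{x}^2+\frac{\norm{x}^2}{K}\right).
\]
We construct one polynomial time procedure, which uses only values and subgradients of the norm, and attains the subgaussian rate at confidence $1-\delta$ up to the factor $\kappa(\log(1/\delta))$. It also tolerates adversarial outliers. For every $2$-uniformly convex norm it attains the minimax rate given by the Gaussian mean width. Conversely, over any class of norms defined by the growth of $\kappa$, this factor is optimal up to logarithms, and if $\kappa$ is unbounded then the subgaussian rate requires $\delta^{-\Omega(1)}$ evaluations of the norm. The gap persists outside the oracle model. For a norm given by a program, it is NP-hard to come within a factor $d^{1/4-\eps}$ of the subgaussian rate. Under standard worst-case assumptions, that rate is also out of reach for the mixed norms $\ell_1(\ell_\infty)$ and $\ell_2(\ell_p)$ with $p$ large. All lower bounds hold for i.i.d.\ data without outliers.
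\end{abstract}

\section{Introduction}
Let $S\neq\{0\}$ be a compact, convex and symmetric subset of $\bR^d$ and let $\norm{x}=\max_{v\in S}\inr{v,x}$. We want to estimate, with respect to this (pseudo-)norm, the mean $\mu^*$ of $N$ i.i.d.\ random vectors $X_1,\ldots,X_N$ whose covariance matrix $\Sigma$ exists but is unknown. The confidence level is $1-\delta$ and we write $L=\log(1/\delta)\ge1$. The relevant quantities are the Rademacher complexity, the Gaussian mean width and the weak standard deviation:
\[
\Rad=\bE\Big\|\frac1{\sqrt N}\sum_{i=1}^N\eps_i(X_i-\mu^*)\Big\|,\qquad \ell^*=\bE\|\Sigma^{1/2}G\|,\qquad \sigma=\max_{v\in S}\|\Sigma^{1/2}v\|_2 .
\]
Here the $\eps_i$ are independent random signs and $G\sim\cN(0,I_d)$. The problem was introduced by Lugosi and Mendelson \cite{LM}. Their upper bound was simplified in \cite{CHKRT,DL}, and Depersin and Lecu\'e \cite{DL} identified the optimal rate for Gaussian data.

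\begin{Theorem}[\cite{LM,CHKRT,DL}]\label{th:known}
There are absolute constants $c,C>0$ such that, for every norm, $\delta\le 1/4$ and $N\ge CL$, some estimator satisfies $\norm{\hat\mu-\mu^*}\le C(\Rad+\sigma\sqrt L)/\sqrt N$ with probability at least $1-\delta$. For Gaussian data, no estimator achieves a radius smaller than $c(\ell^*+\sigma\sqrt L)/\sqrt N$ at this confidence for all $\mu^*$.
\end{Theorem}

The difference between $\Rad$ and $\ell^*$ is studied in \cite{BM,ACHLZ}. Our subject is whether the upper bound can be reached by an algorithm. This question motivates \cite{DL}, where the estimator minimizes a convex function. However, evaluating that function requires maximizing a median over $S$, and the subgradient algorithm proposed in \cite{DL} comes without a convergence proof. Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni \cite{CHKRT} reach the rate in time ${\rm poly}(N,d,1/\delta)$, given an oracle for the norm. This is exponential in $L$, whereas subgaussian estimators are designed for large $L$.

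Time ${\rm poly}(N,d,L)$ is possible for the Euclidean norm \cite{Hop,CFB,DL2}. For other norms, the usual route requires an approximation algorithm for maximizing quadratic forms over $S$. Steinhardt, Charikar and Valiant \cite{SCV} take such an algorithm as a hypothesis, and check it for $\ell_p$ with $p\le2$. They also showed that strong convexity of the norm gives resilient data sets a core of bounded variance. Bhattiprolu, Lee and Naor \cite{BLN} provide such algorithms for further families of bodies, and show that a bounded type $2$ constant does not suffice in general. For $\ell_p$ with $p>2$, see \cite{HT}. Hardness of this subproblem does not exclude a different estimator. The evidence we know of against all estimators concerns specific problems, and rests on restricted models of computation, planted problems or variants of small-set expansion \cite{DKS,BB,HL}.

We show that the cost of polynomial time is determined by the uniform convexity of the norm, measured by the function $\kappa$ of the abstract. One algorithm achieves, for every norm, the radius
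\[
C\,\kappa(L)\,\frac{\Rad+\sigma\sqrt L}{\sqrt N}
\]
(Theorem~\ref{th:upper}). For $2$-uniformly convex norms this matches the Gaussian lower bound of Theorem~\ref{th:known}. For every prescribed growth of $\kappa$, the factor $\kappa(L)$ is optimal up to logarithms among procedures that make polynomially many calls to the norm (Theorem~\ref{th:oracle}). This gives a dichotomy: either ${\rm poly}(L)$ calls are enough for the subgaussian rate, or the ${\rm poly}(1/\delta)$ calls of \cite{CHKRT} are necessary. Finally, Theorems~\ref{th:NP} and~\ref{th:mixed} rule out all efficient estimators for explicit norms, under worst-case assumptions on satisfiability.

Section~\ref{sec:lower} contains the lower bounds and Section~\ref{sec:upper} the procedure and its guarantees. Proofs are in Section~\ref{sec:proofs}. The letters $c,C$ denote positive absolute constants that may change from line to line.

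\section{Computational lower bounds for mean estimation w.r.t.\ a norm}\label{sec:lower}
To make the lower bounds as strong as possible, we compare estimators with a rate that dominates both rates in Theorem~\ref{th:known}.

\begin{Definition}
A possibly randomized estimator is \emph{$\lambda$-subgaussian} at $(N,\delta)$ if, for every distribution with a covariance matrix,
\[
\bP\left[\norm{\hat\mu-\mu^*}>\lambda\,\frac{\Rad+\ell^*+\sigma\sqrt L}{\sqrt N}\right]\le\delta .
\]
A procedure is $\lambda$-subgaussian if, for some constant $B$, this holds whenever $N\ge BL$.
\end{Definition}

\begin{Definition}
Let $\Delta(x,y)=\frac12(\norm{x+y}^2+\norm{x-y}^2)-\norm x^2\ge0$. For $K\ge1$, let $\kappa(K)$ be the smallest number such that
\begin{equation}\label{eq:kappa}
\norm y^2\le\kappa(K)^2\big(\Delta(x,y)+\norm x^2/K\big)\qquad\text{for all }x,y .
\end{equation}
A \emph{profile} is a nondecreasing function $\phi$ on $[1,\infty)$ such that $\phi(1)=1$ and $\phi(K)/\sqrt K$ is nonincreasing. We denote by $\cU_\phi$ the class of finite-dimensional norms with $\kappa\le\sqrt2\,\phi$.
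\end{Definition}

The number $\kappa(\infty)=\sup_K\kappa(K)$ is the usual $2$-uniform convexity constant.

\begin{Proposition}\label{prop:profile}
(a) For every norm, $\kappa$ is a profile. In particular $\kappa(K)\le\sqrt K$.

(b) Let $2\le q<\infty$. If $\norm x^q+\Lambda^{-q}\norm y^q\le\frac12(\norm{x+y}^q+\norm{x-y}^q)$ for all $x,y$, then $\kappa(K)\le C_q\Lambda K^{1/2-1/q}$.

(c) If $\kappa(\infty)<\infty$, then $\Rad\le\kappa(\infty)(\ell^*+\sigma)$.
\end{Proposition}

For subspaces of $L_p$ and of the Schatten class $S_p$, one has $\kappa(\infty)\le(p-1)^{-1/2}$ when $1<p\le2$, and (b) applies with $q=p$ and $\Lambda=1$ when $2\le p<\infty$; see \cite{BCL}.

\paragraph{Norms given by an oracle.}
An \emph{oracle call} at $x$ returns $\norm x$ and a subgradient, that is, some $v\in S$ with $\inr{v,x}=\norm x$ (with $v=0$ if $x=0$). In the next result only the number of calls is restricted, and all other computation is free.

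\begin{Theorem}\label{th:oracle}
Let $\phi$ be a profile, $N\ge L$ and $T\ge2$. Suppose that a procedure makes at most $T$ oracle calls and is $\lambda$-subgaussian at $(N,\delta)$ for every norm in $\cU_\phi$ of dimension $d\le L$. Then
\[
\lambda\ge\frac{\phi(K)}{900\sqrt{\log\phi(K)}}
\]
for every $K$ such that $\phi(K)\ge6$ and $512\,NK\log\phi(K)\log T\le L^2$.
\end{Theorem}

Take $N$ proportional to $L$. If $T$ is polynomial in $L$, we may choose $K\sim L/\log^2L$, and we get $\lambda\gtrsim\phi(L)/\log^{3/2}L$ as soon as the right-hand side is large. If instead $\lambda$ is a constant and $\phi$ is unbounded, we fix $K$ with $\phi(K)$ large and get $T\ge\delta^{-c'}$ for some $c'>0$. The algorithm of \cite{DL} is an oracle procedure, so on some norms it needs exponentially many steps to be subgaussian.

\paragraph{Explicit norms.}
The same phenomenon occurs when nothing is hidden from the statistician. In the next two theorems the data are rational, and polynomial time means randomized time polynomial in $L$ and in the bit length of the input. A \emph{program} for a norm is the code of a Turing machine which, within a fixed polynomial time bound, maps a rational $x$ to $\norm x^2$ and a subgradient of $\norm\cdot^2$ at $x$.

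\begin{Theorem}\label{th:NP}
Assume ${\rm NP}\not\subseteq{\rm BPP}$, and consider polynomial time procedures that receive a program for a norm in $\cU_\phi$. If $\phi$ is unbounded, none of them is $\lambda$-subgaussian for a constant $\lambda$. If $\phi(K)=K^\alpha$ with $0<\alpha\le1/2$, none of them is $d^{\alpha/2-\eps}$-subgaussian, for any $\eps>0$.
\end{Theorem}

The case $\alpha=1/2$ is the class of all norms. Hardness also holds for classical norms, fixed in advance. For a $d_1\times d_2$ matrix $y$ with rows $y_i$, the $\ell_r(\ell_p)$ norm is $(\sum_i\norm{y_i}_p^r)^{1/r}$, and $d=d_1d_2$.

\begin{Theorem}\label{th:mixed}
There is an absolute constant $p_0$ such that the following holds for all $1\le r\le2$.

(a) If, for some $\eps>0$, a polynomial time procedure is $\exp((\log d)^{1-\eps})$-subgaussian for the $\ell_r(\ell_\infty)$ norms, then every problem in {\rm NP} can be solved in randomized quasi-polynomial time.

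(b) If, for some $p\ge p_0$ and some constant $\lambda$, a polynomial time procedure is $\lambda$-subgaussian for the $\ell_r(\ell_p)$ norms, then {\rm 3-SAT} on $n$ variables can be solved in randomized time $2^{O(\sqrt n)}$.
\end{Theorem}

The conclusion of (b) contradicts the randomized exponential time hypothesis. In contrast, $\ell_2(\ell_p)$ is $2$-uniformly convex for $1<p\le2$, so it is tractable by the results of the next section.

\section{A polynomial time procedure}\label{sec:upper}
In this section we count oracle calls, arithmetic operations on real numbers, and draws of uniform or Gaussian variables. The degrees of the polynomials are large and we have not tried to reduce them.

\subsection{Construction of the estimator}
The main step is an approximation algorithm. For $y_1,\ldots,y_K\in\bR^d$, put $Ah=\sum_kh_ky_k$ and
\begin{equation}\label{eq:Psi}
\Psi(y)=\max_{h\in[-1,1]^K}\norm{Ah}=\max_{v\in S}\sum_{k=1}^K|\inr{v,y_k}| .
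\end{equation}

\begin{Proposition}\label{prop:walk}
Using ${\rm poly}(K,d)$ operations and ${\rm poly}(K)$ oracle calls, one can find $v\in S$ such that, with probability at least $1-e^{-2K}$,
\[
\sum_{k=1}^K|\inr{v,y_k}|\ge\frac{\Psi(y)}{160\,\kappa(K)} .
\]
\end{Proposition}

No convex relaxation of \eqref{eq:Psi} needs to be known in advance. Instead, at each point we use the Hessian of a smoothed version of $x\mapsto\norm{Ax}^2$. By \eqref{eq:kappa}, this quadratic form is large in the unknown optimal direction, unless the current value is already large. We follow it along a martingale in the cube. Walks in the cube driven by a semidefinite program are due to Bansal \cite{Ban}, ascent along the Hessian is used for spin glasses by Subag \cite{Sub}, and the rounding step is that of Nesterov \cite{Nes}.

Let $\zeta$ have the density $\rho(z)=\prod_{k\le K}\rho_1(z_k)$, where $\rho_1(t)=\frac{315}{256}(1-t^2)_+^4$. Each coordinate of $\zeta$ is the median of nine uniform variables on $[-1,1]$. We write $|H|_1=\sum_{i,j}|H_{ij}|$.

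\medskip\noindent\textbf{Algorithm 1.} Let $m=C_0K^4$, where $C_0$ is a large even absolute constant, and let $x_0=0\in\bR^K$. For $t=0,\ldots,m^2/2-1$:
\begin{enumerate}
\item Let $\hat H_t$ be the average of $m^2$ independent copies of $\norm{A(x_t+\zeta)}^2\,\nabla^2\rho(\zeta)/\rho(\zeta)$.
\item Let $J_t=\{k:|x_{t,k}|<1\}$. Among the matrices $W\succeq0$ whose diagonal is the indicator of $J_t$, find $W_t$ maximizing $\inr{\hat H_t,W}$ up to an additive error $|\hat H_t|_1/m$.
\item Draw $g\sim\cN(0,W_t)$ and set $x_{t+1}=x_t+{\rm sign}(g)/m$, where ${\rm sign}(0)=0$.
\end{enumerate}
Return $h=(x_{m^2/2}+\zeta)/2$, with a fresh copy of $\zeta$.
\medskip

We then apply the filtering method of \cite{DKK} to bucketed means, as is done in the Euclidean case in \cite{HLZ,DKP}. Our scores are absolute deviations from a median.

\medskip\noindent\textbf{Algorithm 2.} Let $Z_1,\ldots,Z_K$ be the means of $K$ fixed disjoint blocks of $\lfloor N/K\rfloor$ data. Start from $w=(1,\ldots,1)$. While $\sum_kw_k\ge3K/4$:
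\begin{enumerate}
\item Let $\bar Z_w=\sum_kw_kZ_k/\sum_kw_k$. Apply Proposition~\ref{prop:walk} to $y_k=w_k(Z_k-\bar Z_w)$ to get $v$, and record $\psi(w)=\sum_k|\inr{v,y_k}|$. If $\psi(w)=0$, leave the loop.
\item Let $s_k$ be the distance from $\inr{v,Z_k}$ to a median of $(\inr{v,Z_j})_{j\le K}$. Replace each $w_k$ by $w_k\big(1-s_k/\max_{j:w_j>0}s_j\big)$.
\end{enumerate}
Return $\hat\mu_K=\bar Z_w$ for the $w$ with the smallest recorded $\psi(w)$.
\medskip

Each update sets a positive weight to zero, so there are at most $K$ passes. The procedure uses no knowledge of $\kappa$ or of $\Sigma$.

\subsection{Statistical bounds in the adversarial corruption model}
We work in the model of \cite{DL}.

\begin{Assumption}\label{ass}
The vectors $\tilde X_1,\ldots,\tilde X_N$ are independent, with mean $\mu^*$ and covariance matrices $\preceq\Sigma$. The observed sample $X_1,\ldots,X_N$ differs from them in at most $|\cO|$ positions. These positions and the new values may depend on the $\tilde X_i$ in any way.
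\end{Assumption}

Under this assumption, $\Rad$ refers to the uncorrupted vectors $\tilde X_i$.

\begin{Theorem}\label{th:upper}
Suppose that Assumption~\ref{ass} holds and that $16|\cO|\le K\le N$. Algorithm~2 uses ${\rm poly}(N,d)$ operations and ${\rm poly}(K)$ oracle calls. With probability at least $1-2e^{-K/512}$,
\[
\norm{\hat\mu_K-\mu^*}\le C\kappa(K)\left(\frac{\Rad}{\sqrt N}+\sigma\sqrt{\frac KN}\right).
\]
If the norm is $2$-uniformly convex, the right-hand side is at most $C\kappa(\infty)^2(\ell^*+\sigma\sqrt K)/\sqrt N$.
\end{Theorem}

With $K=\lceil512\log(2/\delta)\rceil$, the estimator is $C\kappa(L)$-subgaussian whenever $N\ge1024L$. For $2$-uniformly convex norms, the Gaussian minimax rate is therefore attained in polynomial time under two moments. For $\phi(K)=K^{1/2-1/q}$, Theorems~\ref{th:oracle} and~\ref{th:upper} show that the best factor available in polynomial time over $\cU_\phi$, in the worst case over $N$ and $d$, is $L^{1/2-1/q}$ up to $\log^{3/2}L$. The two theorems also give the announced dichotomy.

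\begin{Theorem}\label{th:dichotomy}
Let $\phi$ be a profile. If $\phi$ is bounded, there is a polynomial time oracle procedure that is $O(1)$-subgaussian for all norms in $\cU_\phi$. If $\phi$ is unbounded, every oracle procedure that is $O(1)$-subgaussian for all norms in $\cU_\phi$ makes $\delta^{-\Omega(1)}$ calls on some instances with $N,d=O(L)$, as $\delta\to0$.
\end{Theorem}

The dichotomy concerns classes of norms. A particular norm without $2$-uniform convexity may be tractable for other reasons, as $\ell_\infty$ is. Our results do not decide the cases of $\ell_p$ with $2<p<\infty$ or of the spectral norm.

\section{Proofs}\label{sec:proofs}
\paragraph{Proof of Proposition~\ref{prop:profile}.}
(a) Convexity gives $\norm y^2\le\Delta(x,y)+\norm x^2$, with equality at $x=0$. Hence $\kappa(1)=1$. Both monotonicity properties follow from $\Delta\ge0$.

(b) Put $a=\norm{x+y}$ and $b=\norm{x-y}$, and normalize so that $a^2=1+s$ and $b^2=1-s$. Then $\norm x^2=1-\Delta$. Since $\norm x\le(a+b)/2\le1$, we have $s^2\le(a-b)^2=4-(a+b)^2\le4\Delta$. Therefore
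\[
\Lambda^{-q}\norm y^q\le\tfrac12(a^q+b^q)-\norm x^q\le(1+C_qs^2)-(1-q\Delta/2)\le C_q'\Delta .
\]
The number $D=\Delta+\norm x^2/K$ is at least $\max(\Delta,1/K)$, so $\Delta^{2/q}\le DK^{1-2/q}$. This proves (b).

(c) Let $Y_1,Y_2,\ldots$ be independent copies of the symmetric vector $N^{-1/2}\sum_i\eps_i(X_i-\mu^*)$. By induction on $n$, $\bE\norm{Y_1+\cdots+Y_n}^2\ge n\kappa(\infty)^{-2}\bE\norm{Y_1}^2$. The central limit theorem in $\bR^d$ holds with convergence of second moments, so $\Rad^2\le\kappa(\infty)^2\bE\|\Sigma^{1/2}G\|^2$. By Jensen's inequality this remains true if the covariance of $Y_1$ is only $\preceq\Sigma$. The Gaussian Poincar\'e inequality gives $\bE\|\Sigma^{1/2}G\|^2\le(\ell^*)^2+\sigma^2$.\qed

\paragraph{A change of measure.}
The three lower bounds rest on the familiar fact that a very high confidence level forces robustness. For a distribution $P$ on $\bR^d$, let $\mu_P$ be its mean and $\sigma(P)$ its weak standard deviation.

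\begin{Lemma}\label{lem:change}
Let $(y_i)_{i\in\Omega}$ be a finite family in $\bR^d$, and let $O\subset\Omega$ satisfy $|O|\le\varepsilon|\Omega|$ with $0<\varepsilon\le1/2$. Let $Q$ and $Q'$ be the laws of $y_i$ for $i$ uniform in $\Omega$ and in $\Omega\setminus O$. Suppose that $M\ge2$ and
\[
\sigma(Q')\le\sigma_0,\qquad\sigma(Q)\le M\sigma_0,\qquad L\ge\max(d,5),\qquad L/64\le\varepsilon N\log M\le L/32 .
\]
Run an estimator that is $\lambda$-subgaussian at $(N,\delta)$ on $N$ i.i.d.\ points drawn from $Q$. Then, with probability at least $3/4$,
\begin{equation}\label{eq:change}
\norm{\hat\mu-\mu_Q-(1-M^{-2})(\mu_{Q'}-\mu_Q)}\le42\lambda\sigma_0\sqrt{\varepsilon\log M}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $P=(1-M^{-2})Q'+M^{-2}Q$. The left-hand side of \eqref{eq:change} is $\norm{\hat\mu-\mu_P}$. By Cauchy--Schwarz, $\norm{\mu_{Q'}-\mu_Q}^2\le\frac{\varepsilon}{1-\varepsilon}\sigma(Q)^2\le M^2\sigma_0^2$. Taking second moments about $\mu_{Q'}$, we get $\sigma(P)^2\le3\sigma_0^2$. We always have $\|\Sigma^{1/2}h\|\le\sigma\norm h_2$, hence $\Rad,\ell^*\le\sigma\sqrt d$. The radius guaranteed under $P$ is thus at most $3\sqrt3\lambda\sigma_0\sqrt{L/N}$, which is at most the right-hand side of \eqref{eq:change}.

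At the level of indices, the likelihood ratio of $Q$ to $P$ is $M^2$ on $O$ and at most $1$ elsewhere. By Markov's inequality, with $Q$-probability at least $7/8$, at most $8\varepsilon N$ sampled indices lie in $O$. On this event the likelihood ratio of the sample is at most $M^{16\varepsilon N}\le e^{L/2}$. So \eqref{eq:change} fails with probability at most $1/8+e^{L/2}\delta\le1/4$.
\end{proof}

Lemma~\ref{lem:change} yields a test. Let $g>0$ and suppose that $\lambda\le g/(200\sqrt{\log M})$. Then, with probability at least $3/4$,
\begin{equation}\label{eq:test}
\frac{\norm{\hat\mu-\mu_Q}}{g\sigma_0\sqrt\varepsilon}\ \begin{cases}\le1/4&\text{if }O=\emptyset,\\ \ge1/2&\text{if }\norm{\mu_{Q'}-\mu_Q}\ge g\sigma_0\sqrt\varepsilon.\end{cases}
\end{equation}

\paragraph{Norms with a hidden direction.}
Hiding a direction in a Euclidean ball is a classical device for oracle lower bounds; see \cite{BGK}. Here we must also control the profile, and provide data that do not depend on the hidden direction.

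Let $k\ge2$, $\Omega=[s]\times[k]$, $d=sk$ and $\varepsilon=1/k$. Let $(y_i)_{i\in\Omega}$ be the canonical basis of $\bR^\Omega$. For $a\in[k]^s$, let $O=\{(t,a_t):t\in[s]\}$ and $u_a=s^{-1/2}(\mathbf 1_O-\varepsilon\mathbf 1_\Omega)$, so that $\norm{u_a}_2^2=1-\varepsilon$. Given $K\ge1$ and $3\le M\le\phi(K)/2$, put $\theta^2=M^2/K\le1/4$ and
\[
n_a(x)^2=(1-\theta^2)\norm x_2^2+M^2\inr{u_a,x}^2,\qquad\norm x_{(a)}=\max\big(\norm x_2,n_a(x)\big).
\]

\begin{Lemma}\label{lem:hidden}
(i) The norm $\norm\cdot_{(a)}$ equals $\norm\cdot_2$ on the cone $\{x:|\inr{u_a,x}|\le\norm x_2/\sqrt K\}$.

(ii) It belongs to $\cU_\phi$.

(iii) For this norm and $\sigma_0=\sqrt{2/d}$, we have $\sigma(Q')\le\sigma_0$ and $\sigma(Q)\le M\sigma_0$. The vector $\mu_{Q'}-\mu_Q$ is a multiple of $u_a$, and its norm is at least $(M/2)\sigma_0\sqrt\varepsilon$.
\end{Lemma}

\begin{proof}
Part (i) follows from the definition.

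For (ii), note that $\frac12\norm x_{(a)}^2\le n_a(x)^2\le\norm x_{(a)}^2\le n_a(x)^2+\theta^2\norm x_{(a)}^2$. The parallelogram identity for $n_a$ gives $\Delta(x,y)\ge\frac12\norm y_{(a)}^2-\theta^2\norm x_{(a)}^2$. For $K'\le K$, this shows that $\kappa(K')^2\le2\max(1,M^2K'/K)\le2\phi(K')^2$. Next, apply the parallelogram identity to whichever of the two Hilbertian norms is larger at $x$. This gives $\Delta(x,y)\ge\min(\norm y_2^2,n_a(y)^2)\ge\norm y_{(a)}^2/(1+M^2)$. So $\kappa(K')^2\le1+M^2\le2\phi(K')^2$ for $K'\ge K$.

For (iii), recall that $\sigma=\max_{\norm h_2\le1}\|\Sigma^{1/2}h\|_{(a)}$. The covariance of $Q'$ is $\preceq(2/d)I_d$. Its range is orthogonal to $u_a$, because $u_a$ is constant outside $O$. So $\sigma(Q')\le\sigma_0$ by (i). The covariance of $Q$ is $\preceq I_d/d$, so $\sigma(Q)^2\le(1+M^2)/d\le M^2\sigma_0^2$. Finally, $\mu_{Q'}-\mu_Q=-\sqrt s\,u_a/(d-s)$. Its norm is at least $M|\inr{u_a,\mu_{Q'}-\mu_Q}|=M\sqrt s/d=M\sigma_0\sqrt{\varepsilon/2}$.
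\end{proof}

\paragraph{Proof of Theorem~\ref{th:oracle}.}
Take $M=\phi(K)/2$, $k=\lceil32N\log M/L\rceil$ and $s=\lfloor L/k\rfloor$. Then $k\le64N\log M/L$, so $L/k\ge8K\log T$ and $s\ge4K\log T$. By Lemma~\ref{lem:hidden}, Lemma~\ref{lem:change} applies for every $a$.

Run the procedure on a sample from $Q$, with the oracle of the Euclidean norm. Draw $a$ uniformly and independently of this run. For fixed $x\ne0$, the number $\inr{u_a,x}$ is a sum of $s$ independent centered variables. The $t$-th one ranges over an interval of length at most $\sqrt{2/s}\norm{x_{t,\cdot}}_2$. Hoeffding's inequality gives
\[
\bP\big[|\inr{u_a,x}|\ge\norm x_2/\sqrt K\big]\le2e^{-s/K}\le2T^{-4}.
\]
Apply this to the queries and to $z=\hat\mu-\mu_Q$, and note that $2(T+1)T^{-4}\le1/2$. Hence there is an $a$ for which, with probability at least $1/2$, each of these vectors is zero or lies in the interior of the cone of Lemma~\ref{lem:hidden}(i). On that event the run with the oracle of $\norm\cdot_{(a)}$ is identical, and $\norm z_{(a)}=\norm z_2$. With positive probability, \eqref{eq:change} holds as well.

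Put $z^*=(1-M^{-2})(\mu_{Q'}-\mu_Q)$. It is a multiple of $u_a$, so $\norm{z^*}_{(a)}\ge M\norm{u_a}_2\norm{z^*}_2\ge2\norm{z^*}_2$. On the other hand,
\[
\norm{z^*}_{(a)}\le\norm z_2+\norm{z-z^*}_{(a)}\le\norm{z^*}_2+2\norm{z-z^*}_{(a)} .
\]
Therefore $\norm{z-z^*}_{(a)}\ge\frac14\norm{z^*}_{(a)}\ge\frac3{32}M\sigma_0\sqrt\varepsilon$. Comparing with \eqref{eq:change} gives $\lambda\ge M/(448\sqrt{\log M})$.\qed

\paragraph{Proof of Theorem~\ref{th:NP}.}
Valiant and Vazirani \cite{VV} give a randomized polynomial time map which keeps unsatisfiable formulas unsatisfiable, and which sends a satisfiable formula in $n$ variables to a uniquely satisfiable one with probability $\Omega(1/n)$. So it suffices to decide satisfiability for formulas in $n$ variables with at most one solution.

Let $q\ge16n$ be a prime. Use the construction above with $s=k=q$, $\Omega=\bF_q^2$ and $K=q/(16n)$. Identify an assignment with the polynomial $a\in\bF_q[X]$ of degree less than $n$ that has these $0/1$ coefficients, and put $a_t=a(t)$. To the formula we attach the norm $\norm\cdot_{(a)}$ if $a$ is its solution, and the norm $\norm\cdot_2$ (with $O=\emptyset$) if it has none.

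We claim that a program for this norm can be written down from the formula alone. It uses the list decoding method of Guruswami and Sudan \cite{GS}. Given $x\ne0$, let $w$ be $\pm x/\norm x_2$ with the mean of each row subtracted; we try both signs. Put $m_{t,b}=\lfloor q\max(w_{t,b},0)\rfloor$. Requiring a polynomial $F(X,Y)$ to vanish to order $m_{t,b}$ at each $(t,b)$ imposes $\sum m_{t,b}(m_{t,b}+1)/2\le\sum m_{t,b}^2\le q^2$ linear conditions. There are at least $2q^2$ monomials $X^iY^j$ with $i+nj\le2q\sqrt n$. So linear algebra finds a nonzero solution $F$ in their span.

Suppose that $|\inr{u_a,x}|\ge\norm x_2/\sqrt K$. Then $\sum_tw_{t,a(t)}\ge4\sqrt n$ for one of the two signs. The polynomial $F(X,a(X))$ has degree at most $2q\sqrt n$ and at least $4q\sqrt n-q$ zeros, counted with multiplicity. Hence it is zero, and $Y-a(X)$ divides $F$. All factors of this form can be listed in time ${\rm poly}(q)$; see \cite{GS}. The program checks whether one of them is a solution of the formula. If so, it knows $u_a$ and evaluates the norm. If not, it answers as for $\norm\cdot_2$, which is correct by Lemma~\ref{lem:hidden}(i). All its answers are rational when $M$ is an integer. This proves the claim.

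Now take $L=d=q^2$ and $N$ as in Lemma~\ref{lem:change}. Then $N\le q^3$ and $N/L\to\infty$. The distribution $Q$ does not depend on the formula. By \eqref{eq:test} with $g=M/2$, a polynomial time $\lambda$-subgaussian procedure decides satisfiability as soon as $\lambda\le M/(400\sqrt{\log M})$.

If $\phi$ is unbounded and $\lambda$ is constant, we take for $M$ a large constant, and then $q/n$ large enough that $M\le\phi(K)/2$. If $\phi(K)=K^\alpha$, we take $q\in[n^D,2n^D]$, and $M=n^{D'}$ with $D'$ the largest integer less than $\alpha(D-1)$. For $D$ and $n$ large, $d^{\alpha/2-\eps/2}\le M\le\phi(K)/2$, which suffices.\qed

\paragraph{Proof of Theorem~\ref{th:mixed}.}
The norm is now fixed, so the formula has to be encoded in the data. We use the standard algebraic tools of probabilistically checkable proofs \cite{ALMSS,AS}. The additional requirement is uniqueness. In the satisfiable case, the data must have a small weak variance once the points of the correct proof are removed. We need the following low degree test, whose first version is due to Arora and Sudan \cite{AS}.

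\begin{Theorem}[Harsha, Kumar, Saptharishi and Sudan \cite{HKSS}]\label{th:ldt}
There is an absolute constant $\tau_0\in(0,1]$ with the following property. Let $f:\bF_q^n\to\bF_q$ and $\eta_0>(k/q)^{\tau_0}$. For each line, consider the largest fraction of its points on which $f$ agrees with a univariate polynomial of degree at most $k$. If the average of this fraction over all lines is at least $2\eta_0$, then $f$ agrees with a polynomial of total degree at most $k$ on a fraction at least $\eta_0$ of $\bF_q^n$.
\end{Theorem}

Let $k\ge1$ and $m\ge2$. Let $q\ge(k+1)^8$ be a prime larger than a suitable absolute constant. Put $\bF=\bF_q$ and $\eta=q^{-\tau_0/4}$.

\emph{Step 1: identities with at most one solution.} Consider a Boolean circuit with fewer than $m^k$ inputs and gates, and with at most one satisfying input. Introduce an unknown for the constant $1$, for each input and for each gate, and pad with unknowns that are forced to vanish. We obtain a system over $\bF$,
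\begin{equation}\label{eq:system}
a_{(1,\ldots,1)}=1,\qquad\sum_{i,j\in[m]^k}\Gamma_{lij}a_ia_j=0\quad(l\in[m]^k),
\end{equation}
whose solutions correspond bijectively to the satisfying inputs.

For $x\in(\bF^m)^k$ and $i\in[m]^k$, write $x^i=\prod_{\nu\le k}x_{\nu,i_\nu}$. Put $\Gamma(z,x,y)=\sum_{l,i,j}\Gamma_{lij}z^lx^iy^j$. Let $V=(\bF^m)^{\otimes5}$ and $J=\sum_{i,j\in[m]}e_i\otimes e_j\otimes e_i\otimes e_j$. Let $E=(\bF^m)^k\times V^k=\bF^n$, where $n=k(m+m^5)$. For a function $P:E\to\bF$, put $P_1=P(\cdot,0)$ and $P_2=P(0,\cdot)$. Consider the following identities, in which tensor products are taken in each of the $k$ blocks.
\begin{enumerate}
\item $P(x,w)=P_1(x)+P_2(w)$ and $P_1(e_1,\ldots,e_1)=1$.
\item $P_1$ and $P_2$ are additive in each of their $k$ blocks.
\item $P_2(z\otimes x\otimes y\otimes x'\otimes y')=\Gamma(z,x,y)P_1(x')P_1(y')$.
\item $P_2(z\otimes J)=0$.
\end{enumerate}
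Since $q$ is prime, the first two say that $P$ is the sum of two $k$-linear forms, with $P_1(x)=\sum_ia_ix^i$ and $a_{(1,\ldots,1)}=1$. Given $a$, exactly one $k$-linear form $P_2$ satisfies the third identity. The fourth then reads $\sum_lz^l\sum_{i,j}\Gamma_{lij}a_ia_j=0$. So the identities have no solution if \eqref{eq:system} has none. Otherwise they have exactly one solution $P^*$, and it has degree $k$.

The \emph{test} checks all these identities at uniformly random arguments $\omega$, which consist of $O(k^2m^5)$ field elements. It reads $P$ at $R=6k+8$ points. If $P$ has degree at most $k$, each identity has degree at most $5k$ in $\omega$. By the Schwartz--Zippel lemma, such a $P$ passes with probability at most $5k/q$, unless it is $P^*$.

\emph{Step 2: rows and columns.} Let $\gamma_\omega:\bF\to E$ be the curve of degree less than $R$ that passes through the $R$ queried points at $s=1,\ldots,R$. A \emph{row} is a triple $u=(\omega,\beta_0,\beta_1)$ with $\beta_0,\beta_1\in E$. It defines the surface
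\[
\gamma_u(s,t)=\gamma_\omega(s)+(\beta_0+t\beta_1)\prod_{j=1}^R(s-j).
\]
A \emph{column} is a polynomial $\chi(s,t)$ of degree at most $kR$ in $s$ and at most $k$ in $t$. Row $u$ \emph{accepts} $\chi$ if the answers $\chi(1,0),\ldots,\chi(R,0)$ pass the test $\omega$. There are $d_1=q^{O(k^2m^5)}$ rows and $d_2=q^{(kR+1)(k+1)}$ columns. If $P^*$ exists, then every row $u$ accepts $P^*\circ\gamma_u$.

From now on, $u$, $s\in\bF\setminus\{1,\ldots,R\}$ and $t\in\bF$ are independent and uniform, and $\xi=\gamma_u(s,t)$. Given $(\omega,s)$, the map $\gamma_u(s,\cdot)$ is a uniformly random affine map from $\bF$ to $E$. In particular its $q$ values are uniform and pairwise independent. So $\norm{\bE[f(\xi)|u]}_{L_2}\le q^{-1/2}\norm{f(\xi)}_{L_2}$ for every centered real function $f$. By duality, for all real weights $(\alpha_u)$,
\begin{equation}\label{eq:mixing}
\norm{\bE[\alpha_u|\xi]}_{L_2}\le|\bE\alpha_u|+q^{-1/2}\norm{\alpha_u}_{L_2}.
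\end{equation}

\emph{Step 3: soundness away from the correct proof.} Let $\Omega=E\times\bF$. Let $O$ be the graph of $P^*$ if $P^*$ exists, and $O=\emptyset$ otherwise. Choose any column $\chi_u$ for each row $u$, and put
\[
\pi_x(b)=\bP\big[u\text{ accepts }\chi_u\text{ and }\chi_u(s,t)=b\ \big|\ \xi=x\big].
\]
We claim that, for $x$ uniform in $E$,
\begin{equation}\label{eq:sound}
\bE_x\sum_{b:(x,b)\notin O}\pi_x(b)^2\le\eta .
\end{equation}

First let $P$ be a polynomial of degree at most $k$ other than $P^*$. If $\chi_u=P\circ\gamma_u$ and $u$ accepts $\chi_u$, then $P$ passes the test $\omega$. If $\chi_u\ne P\circ\gamma_u$, these two polynomials agree at $(s,t)$ with probability at most $kR/(q-R)+k/q$. Since $q\ge2R$, it follows that
\begin{equation}\label{eq:wrong}
\bE_x\pi_x(P(x))\le34k^2/q<\eta^2/32 .
\end{equation}

Suppose that \eqref{eq:sound} fails. Let $f(x)$ maximize $\pi_x(b)$ over the $b$ with $(x,b)\notin O$. As $\sum_b\pi_x(b)\le1$, we have $\bE_x\pi_x(f(x))>\eta$. The set $E_0=\{x:\pi_x(f(x))\ge\eta/2\}$ contributes at least $\eta/2$ to this expectation.

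Redefine $f$ outside $E_0$ by independent uniform values. A fixed polynomial agrees with these new values at more than $\eta q^n/16$ points with probability at most $\exp(-2q^{n-2})$, by Hoeffding's inequality and $\eta\ge32/q$. The number of polynomials of degree at most $k$ is at most $\exp((k+1)^n\log q)\le\exp(q^{n/2})$. So we can fix the new values in such a way that no such polynomial has this much agreement outside $E_0$.

We still have $\bP[\chi_u(s,t)=f(\xi)]\ge\eta/2$. The polynomial $\chi_u(s,\cdot)$ has degree at most $k$, and $\gamma_u(s,\cdot)$ parametrizes a uniform line, except with probability $q^{-n}$. So Theorem~\ref{th:ldt} applies with $\eta_0=\eta/8$. It gives a polynomial $P$ of degree at most $k$ that agrees with $f$ on at least $\eta q^n/8$ points, of which at least $\eta q^n/16$ lie in $E_0$. This $P$ is not $P^*$, because the graph of $f$ over $E_0$ avoids $O$. But $\bE_x\pi_x(P(x))\ge\eta^2/32$, which contradicts \eqref{eq:wrong}. This proves \eqref{eq:sound}.

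\emph{Step 4: the data.} For $(x,b)\in\Omega$, define the $d_1\times d_2$ matrix
\[
y_{x,b}(u,\chi)=q^n\,\mathbf 1\{u\text{ accepts }\chi\}\ \bP_{s,t}\big[\gamma_u(s,t)=x,\ \chi(s,t)=b\big].
\]
These matrices can be computed from the circuit in time ${\rm poly}(d)$. Being $\lambda$-subgaussian is invariant under scaling of the norm, so we may use $\norm y=(\bE_u\norm{y(u,\cdot)}_p^r)^{1/r}$. With $\Lambda=d_2^{1/p}$, we have $\norm y\le\Lambda\max_vv(y)$. The maximum runs over the functionals
\[
v(y)=\bE_u\big[\alpha_u\,y(u,\chi_u)\big],\qquad\bE\alpha_u^2\le1,
\]
where the columns $\chi_u$ are arbitrary. For such a $v$,
\[
v(y_{x,b})=\bE\big[\alpha_u\mathbf 1\{u\text{ accepts }\chi_u,\ \chi_u(s,t)=b\}\ \big|\ \xi=x\big].
\]
Thus $\bE_x\sum_bv(y_{x,b})^2\le\bE(\bE[|\alpha_u|\,|\,\xi])^2\le1$, and $\sigma(Q)\le\Lambda/\sqrt q$.

Now split $\alpha_u$ according to whether $|\alpha_u|\le\eta^{-1/4}$. Apply \eqref{eq:sound} to the small part. Apply \eqref{eq:mixing} to the absolute value of the large part, whose mean is at most $\eta^{1/4}$. This gives
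\[
\Big(\bE_x\sum_{b:(x,b)\notin O}v(y_{x,b})^2\Big)^{1/2}\le\eta^{-1/4}\eta^{1/2}+\eta^{1/4}+q^{-1/2}\le3\eta^{1/4}.
\]
Hence $\sigma(Q')\le\sigma_0:=5\Lambda\eta^{1/4}/\sqrt q$, and $\sigma(Q)\le M\sigma_0$ with $M=\eta^{-1/4}/5$.

If $P^*$ exists, take $\alpha_u=1$ and $\chi_u=P^*\circ\gamma_u$. This functional satisfies $|v(y)|\le\norm y$, and $v(y_{x,b})=\mathbf 1_O(x,b)$. So $\norm{\mu_{Q'}-\mu_Q}\ge1/q=g\sigma_0\sqrt\varepsilon$, where $\varepsilon=1/q$ and $g=M/\Lambda$.

Take $L=d$ and $N$ as in Lemma~\ref{lem:change}, so that $N\le qd$ and $N/L$ is large when $q$ is large. By \eqref{eq:test}, a polynomial time $\lambda$-subgaussian procedure decides the satisfiability of the circuit in time ${\rm poly}(d)$, provided that
\begin{equation}\label{eq:final}
\lambda\le\frac{q^{\tau_0/16}}{1000\,\Lambda\sqrt{\log q}} .
\end{equation}

\emph{Step 5: parameters.} By \cite{VV}, 3-SAT on $n_0$ variables reduces to circuits as in Step~1 of size less than $n_0^{C_1}$, for an absolute integer $C_1$.

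For (a) we have $\Lambda=1$. Take $m=2$, $k=\lceil C_1\log_2n_0\rceil$ and $\log q\sim k^D$, with an integer $D>3/\eps$. Then $\log d=O(k^{D+3})$ is polylogarithmic in $n_0$. Moreover $(\log d)^{1-\eps}=o(\log q)$, so \eqref{eq:final} holds for large $n_0$.

For (b), take $k=10C_1$, $m=\lceil n_0^{1/10}\rceil$ and $p_0=32(kR+1)(k+1)/\tau_0$. Then $\Lambda\le q^{\tau_0/32}$ for $p\ge p_0$. So \eqref{eq:final} holds for a large constant $q$, and $\log d=O(\sqrt{n_0})$.\qed

\paragraph{Proof of Proposition~\ref{prop:walk}.}
By homogeneity we may assume that $\Psi(y)=1$. Write $\kappa=\kappa(K)$, $f(x)=\norm{Ax}^2$ and $F(x)=\bE f(x+\zeta)$. The function $F$ is convex and of class $C^3$. Its Hessian is $H(x)=\bE[f(x+\zeta)\nabla^2\rho(\zeta)/\rho(\zeta)]\succeq0$. The geometry of the norm enters only through the next lemma.

\begin{Lemma}\label{lem:curv}
For all $x\in\bR^K$ and $h\in[-1,1]^K$, we have $h^\top H(x)h\ge\kappa^{-2}\norm{Ah}^2-384F(x)$.
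\end{Lemma}

\begin{proof}
Let $\tau=(192K)^{-1/2}$ and $\rho_0(z)=\min_{|t|\le\tau}\rho(z+th)$. A direct computation gives $\int(\rho_1')^2/\rho_1=12$. By Cauchy--Schwarz and independence, $\int|\partial_h\rho|\le\sqrt{12}\norm h_2$. Since $\rho_0(z)\ge\rho(z)-\int_{-\tau}^\tau|\partial_h\rho(z+th)|dt$, we get $\int\rho_0\ge1-2\tau\sqrt{12K}=1/2$.

For a smooth convex function $\tilde f$,
\[
\tilde f(z+\tau h)+\tilde f(z-\tau h)-2\tilde f(z)=\int_{-\tau}^\tau(\tau-|t|)\,\partial_h^2\tilde f(z+th)\,dt .
\]
Multiply by $\rho_0(z)$ and integrate in $z$. Since $\rho_0(z)\le\rho(z+th)$ and $\partial_h^2\tilde f\ge0$, the right-hand side becomes at most $\tau^2\int\rho\,\partial_h^2\tilde f=\tau^2\int\tilde f\,\partial_h^2\rho$. By mollification, the resulting inequality also holds for $\tilde f=f(x+\cdot)$. Together with \eqref{eq:kappa} and $\rho_0\le\rho$, it gives
\[
\tau^2h^\top H(x)h\ge2\int\Delta\big(A(x+z),\tau Ah\big)\rho_0(z)\,dz\ge\frac{\tau^2\norm{Ah}^2}{\kappa^2}-\frac{2F(x)}K.\qedhere
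\]
\end{proof}

We now analyze Algorithm~1. Let $T=m^2/2$. The process $(x_t)$ is a martingale on the grid $[-1,1]^K\cap m^{-1}\mathbb Z^K$. So $a_t=\bE F(x_t)$ is nondecreasing. For $t\le T$ we have $\bE x_{t,k}^2\le1/2$, hence $\bP[k\in J_t]\ge1/2$.

Let $v^*$ attain the maximum in \eqref{eq:Psi}. Choose $h^*\in\{-1,1\}^K$ with $h_k^*\inr{v^*,y_k}\ge0$ for all $k$. Let $h_t^*$ be $h^*$ with the coordinates outside $J_t$ set to zero. Then $\bE\inr{v^*,Ah_t^*}\ge1/2$, so $\bE\norm{Ah_t^*}^2\ge1/4$.

We have $f\le4$ on $[-2,2]^K$. The entries of $\nabla^2\rho(\zeta)/\rho(\zeta)$ have second moments bounded by an absolute constant, because $\int(\rho_1'')^2/\rho_1<\infty$. Hence $\bE|\hat H_t|_1\le CK^2$ and $\bE|\hat H_t-H(x_t)|_1\le CK^2/m$. The matrix $h_t^*h_t^{*\top}$ is feasible in step~2, and all feasible matrices have entries in $[-1,1]$. By Lemma~\ref{lem:curv},
\[
\bE\inr{H(x_t),W_t}\ge\bE\,h_t^{*\top}H(x_t)h_t^*-\frac{CK^2}m\ge\frac1{4\kappa^2}-384a_t-\frac{CK^2}m .
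\]

Given the past and $W_t$, the vector ${\rm sign}(g)$ is centered. Its covariance is $\frac2\pi\arcsin[W_t]$, where $\arcsin$ acts entrywise. This matrix is $\succeq\frac2\pi W_t$, by the Schur product theorem and the power series of $\arcsin$. On the cube, $|\partial_h^3F|\le4\int|\partial_h^3\rho|\le CK^3$ for $h\in[-1,1]^K$. Taylor's formula therefore gives
\[
a_{t+1}-a_t\ge\frac1{\pi m^2}\left(\frac1{4\kappa^2}-384a_t-\frac{CK^3}m\right)\ge\frac1{\pi m^2}\left(\frac1{8\kappa^2}-384a_T\right).
\]
The last step uses $\kappa^2\le K$ and $m=C_0K^4$ with $C_0$ large. Summing over $t<T$, we get $(2\pi+384)a_T\ge1/(8\kappa^2)$, so $a_T\ge1/(3200\kappa^2)$.

The output $h$ lies in the cube. Thus $\norm{Ah}\le1$, while $\bE\norm{Ah}^2=a_T/4\ge2(160\kappa)^{-2}$. It follows that $\norm{Ah}\ge1/(160\kappa)$ with probability at least $(160\kappa)^{-2}\ge1/(160^2K)$. Run Algorithm~1 independently $2\cdot160^2K^2$ times and keep the $h$ with the largest $\norm{Ah}$. Let $v$ be the subgradient returned at $Ah$. Then $\sum_k|\inr{v,y_k}|\ge\inr{v,Ah}=\norm{Ah}$, and the failure probability is at most $e^{-2K}$.\qed

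\paragraph{Proof of Theorem~\ref{th:upper}.}
We may assume that $K\ge512\log2$, since the statement is empty otherwise. Put $r=16\Rad/\sqrt N+2\sigma\sqrt{2K/N}$. We first show that, with probability at least $1-e^{-K/512}$, there is a set $I\subset[K]$ such that
\begin{equation}\label{eq:good}
|I|\ge7K/8\qquad\text{and}\qquad\max_{v\in S}\sum_{k\in I}|\inr{v,Z_k-\mu^*}|\le rK .
\end{equation}

Let $\tilde Z_k$ be the block means before corruption, and let $n=\lfloor N/K\rfloor\ge N/(2K)$. We use symmetrization over the blocks, the contraction principle, and then symmetrization within the blocks \cite{LT}:
\[
\bE\max_{v\in S}\sum_{k=1}^K|\inr{v,\tilde Z_k-\mu^*}|\le\frac{K\sigma}{\sqrt n}+2\,\bE\Big\|\sum_{k=1}^K\eps_k(\tilde Z_k-\mu^*)\Big\|\le\frac{K\sigma}{\sqrt n}+\frac{4\sqrt N\,\Rad}n\le\frac{rK}2 .
\]
Let $D$ be the smallest number of blocks that must be deleted to make this maximum at most $rK$. By Markov's inequality, $\bP[D=0]\ge1/2$. Changing one block changes $D$ by at most $1$. The bounded differences inequality for the lower tail therefore gives $\bE D\le\sqrt{(K/2)\log2}\le K/32$. For the upper tail it gives $\bP[D>K/16]\le e^{-K/512}$. Deleting also the at most $K/16$ corrupted blocks proves \eqref{eq:good}.

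Assume that \eqref{eq:good} holds and that every call to Proposition~\ref{prop:walk} succeeds. The calls fail with total probability at most $Ke^{-2K}\le e^{-K/512}$.

Consider one pass of Algorithm~2, with direction $v$ and median $\nu$. At least $3K/8$ indices of $I$ satisfy $\inr{v,Z_k}\ge\nu$, and at least $3K/8$ satisfy $\inr{v,Z_k}\le\nu$. By \eqref{eq:good}, $|\nu-\inr{v,\mu^*}|\le8r/3$, and so
\[
\sum_{k\in I}w_ks_k\le4rK .
\]
On the other hand, $|\inr{v,\bar Z_w}-\nu|\sum_kw_k\le\sum_kw_ks_k$, which gives $\sum_kw_ks_k\ge\psi(w)/2$. Hence, if $\psi(w)>16rK$, the update removes less weight from $I$ than from its complement. If this happened at every pass, the total removed weight would never exceed $2|I^c|\le K/4$, and the loop would never end. So some recorded value is at most $16rK$.

The selected $w$ therefore satisfies $\psi(w)\le16rK$ and $\sum_{k\in I}w_k\ge5K/8$. By Proposition~\ref{prop:walk} and \eqref{eq:good}, for every $v\in S$,
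\[
\frac{5K}8|\inr{v,\bar Z_w-\mu^*}|\le\sum_{k\in I}w_k|\inr{v,Z_k-\bar Z_w}|+\sum_{k\in I}w_k|\inr{v,Z_k-\mu^*}|\le160\kappa(K)\cdot16rK+rK .
\]
This proves the first bound. The second follows from Proposition~\ref{prop:profile}(c).\qed

\paragraph{Proof of Theorem~\ref{th:dichotomy}.}
The bounded case follows from Theorem~\ref{th:upper}. Let $\phi$ be unbounded, and let a procedure be $\lambda$-subgaussian for $N\ge BL$, where $B\ge1$. Fix $K$ with $\phi(K)\ge6$ and $\phi(K)>900\lambda\sqrt{\log\phi(K)}$, and take $N=\lceil BL\rceil$. By Theorem~\ref{th:oracle}, any bound $T\ge2$ on the number of calls in dimensions $d\le L$ satisfies $\log T>L/(1024\,BK\log\phi(K))$.\qed

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{ACHLZ} I.~Aden-Ali, Y.~Cherapanamjeri, M.~M.~H{\o}gsgaard, K.~G.~Larsen and N.~Zhivotovskiy. Phase transitions in heavy-tailed mean estimation under $\ell_p$ norms. arXiv:2611.20176, 2026.
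\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 1998.
\bibitem{AS} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica}, 2003.
\bibitem{BCL} K.~Ball, E.~Carlen and E.~Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.}, 1994.
\bibitem{Ban} N.~Bansal. Constructive algorithms for discrepancy minimization. \emph{FOCS}, 2010.
\bibitem{BM} D.~Bartl and S.~Mendelson. Uniform mean estimation via generic chaining. arXiv:2502.15116, 2025.
\bibitem{BLN} V.~Bhattiprolu, E.~Lee and A.~Naor. A framework for quadratic form maximization over convex sets through nonconvex relaxations. \emph{STOC}, 2021.
\bibitem{BB} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.
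\bibitem{BGK} A.~Brieden, P.~Gritzmann, R.~Kannan, V.~Klee, L.~Lov\'asz and M.~Simonovits. Deterministic and randomized polynomial-time approximation of radii. \emph{Mathematika}, 2001.
\bibitem{CFB} Y.~Cherapanamjeri, N.~Flammarion and P.~Bartlett. Fast mean estimation with sub-Gaussian rates. \emph{COLT}, 2019.
\bibitem{CHKRT} Y.~Cherapanamjeri, S.~Hopkins, T.~Kathuria, P.~Raghavendra and N.~Tripuraneni. Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. \emph{STOC}, 2020.
\bibitem{DL} J.~Depersin and G.~Lecu\'e. Optimal robust mean and location estimation via convex programs with respect to any pseudo-norms. arXiv:2102.00995, 2021.
\bibitem{DL2} J.~Depersin and G.~Lecu\'e. Robust sub-Gaussian estimation of a mean vector in nearly linear time. \emph{Ann. Statist.}, 2022.
\bibitem{DKK} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and A.~Stewart. Robust estimators in high dimensions without the computational intractability. \emph{FOCS}, 2016.
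\bibitem{DKP} I.~Diakonikolas, D.~Kane and A.~Pensia. Outlier robust mean estimation with subgaussian rates via stability. \emph{NeurIPS}, 2020.
\bibitem{DKS} I.~Diakonikolas, D.~Kane and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.
\bibitem{GS} V.~Guruswami and M.~Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inform. Theory}, 1999.
\bibitem{HKSS} P.~Harsha, M.~Kumar, R.~Saptharishi and M.~Sudan. An improved line-point low-degree test. arXiv:2311.12752, 2023.
\bibitem{Hop} S.~Hopkins. Mean estimation with sub-Gaussian rates in polynomial time. \emph{Ann. Statist.}, 2020.
\bibitem{HL} S.~Hopkins and J.~Li. How hard is robust mean estimation? \emph{COLT}, 2019.
\bibitem{HLZ} S.~Hopkins, J.~Li and F.~Zhang. Robust and heavy-tailed mean estimation made simple, via regret minimization. \emph{NeurIPS}, 2020.
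\bibitem{HT} S.~Hopkins and S.~Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.
\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{LM} G.~Lugosi and S.~Mendelson. Near-optimal mean estimators with respect to general norms. \emph{Probab. Theory Related Fields}, 2019.
\bibitem{Nes} Y.~Nesterov. Semidefinite relaxation and nonconvex quadratic optimization. \emph{Optim. Methods Softw.}, 1998.
\bibitem{SCV} J.~Steinhardt, M.~Charikar and G.~Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. \emph{ITCS}, 2018.
\bibitem{Sub} E.~Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.}, 2021.
\bibitem{VV} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 1986.
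\end{thebibliography}
\end{footnotesize}
\end{document}
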